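\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{atom}[theorem]{}
\numberwithin{equation}{theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bL}{\mathbb L}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
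\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\sD}{\mathsf D}
\newcommand{\sS}{\mathsf S}
\newcommand{\B}{\mathrm B}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QC}{QC}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\tot}{tot}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RG}{\mathrm R\Gamma}

\title[Cohomological amplitude of Hecke operators]{Cohomological amplitude of Hecke operators and the non-generic cohomology of Shimura varieties}
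\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the degrees in which an arbitrary system of spherical Hecke eigenvalues at a split prime can occur in the mod $\ell$ cohomology of a Shimura variety of Hodge type, for $\ell$ larger than the Coxeter number. The bound is the one dictated by Arthur's $\SL_2$, as conjectured by Koshikawa--Shin; for generic eigenvalues it recovers the torsion vanishing theorems of Caraiani--Scholze and Yang--Zhu. We deduce it from a local estimate for Hecke operators on the stack of Langlands parameters. The proof combines the universal trace functor of the derived Satake category with Achar--Hardesty's silting complexes on the nilpotent cone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Origins of the problem}

\begin{atom}
Let $\Sh_K$ be a Shimura variety of dimension $d$, attached to a group $\mathbf G$ and a minuscule cocharacter $\mu$. Let $G$ be the Langlands dual group, and let $p$ be a prime at which $\mathbf G$ is split and $K$ is hyperspecial. Arthur's conjectures \cite{Art} predict how far from the middle degree a system of Hecke eigenvalues can occur in the $L^2$-cohomology of $\Sh_K$: the Lefschetz $\SL_2$ should be the $\SL_2$ of the Arthur parameter, acting through the representation $V_\mu$ of $G$. This $\SL_2$ is visible in the Satake parameter $s\in G$ at $p$, since it provides a nilpotent element $e$ with $\Ad_se=pe$. A single Satake parameter should therefore bound the range of degrees.

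Torsion classes admit neither a spectral decomposition nor a hard Lefschetz theorem. Nevertheless, Caraiani--Scholze \cite{CS1,CS2} found that the prediction survives modulo $\ell$ for certain unitary Shimura varieties when $s$ is \emph{generic}, meaning that there is no such $e\ne0$. Their theorem was extended by Koshikawa \cite{Kos}, Hamann--Lee \cite{HL}, and Daniels--van Hoften--Kim--Zhang \cite{DHKZ}, and then to Shimura varieties of abelian type by Yang--Zhu \cite{YZ}.

Much less is known when $s$ is not generic. Bounds of the expected shape were obtained by Boyer for Harris--Taylor varieties \cite{Boy}, and by Caraiani--Tamiozzo for Hilbert modular varieties \cite{CT}. Koshikawa--Shin \cite{KS} have conjectured that Arthur's $\SL_2$ governs torsion classes in general. To our knowledge, this has remained open.
\end{atom}

\begin{atom}
The categorical local Langlands correspondence \cite{BCHN,Zhu} turns this into a question about coherent sheaves. On the stack $\cX$ of tame Langlands parameters, let $\cS_G$ be the structure sheaf of the unramified locus. There is an ind-coherent sheaf $\cG$ on $\cX$ with
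\begin{equation*}
\RG_c(\Sh_K)[d]\simeq\RHom_{\cX}(V_\mu\otimes\cS_G,\cG).
\end{equation*}
The sheaf $\cS_G$ is the simplest of the partial coherent Springer sheaves, which Propp \cite{Pro} has shown to lie in degree $0$. His theorem describes the universal trace functor of an affine Hecke category with respect to the standard t-structure on $\cX$, for which the Hecke operators $V\otimes-$ are t-exact.

The geometry of $\Sh_K$, however, makes $\cG$ connective for a different t-structure, of automorphic origin. For this t-structure, Hecke operators are t-exact at generic parameters \cite{YZ}, but not in general. In this paper, we bound their failure to be t-exact at every unramified parameter.
\end{atom}

\subsection{Statement of results}

\begin{atom}
\label{atm:N}
Let $k$ be $\overline\Q_\ell$ or $\overline\F_\ell$. In the latter case, assume that $\ell$ exceeds the Coxeter number of each simple factor of $G$. Regard $G$ as a group over $k$, with Lie algebra $\g$ and nilpotent cone $\cN$, and let $q$ be a prime power not divisible by $\ell$. Each $e\in\cN$ has an associated (Jacobson--Morozov) cocharacter $\tau_e$, unique up to conjugacy. For a representation $V$ of $G$, let $N_e(V)$ be the largest weight of $\tau_e$ on $V$. For a semisimple element $s\in G$, set
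\begin{equation*}
N(s,V):=\max\{N_e(V):e\in\cN,\ \Ad_se=qe\}.
\end{equation*}
Our main result is the following, in which $q=p$. It is proved in \S\ref{sec:shimura}.
\end{atom}

\begin{theorem}
\label{thm:shimura}
Let $\Sh_K$ be a Shimura variety of Hodge type and dimension $d$. Let $p\ne2,\ell$ be a prime at which $\mathbf G$ is split, and let $K=K^pK_p$ with $K^p$ neat and $K_p$ hyperspecial. Let $\m$ be a maximal ideal of the spherical Hecke algebra at $p$ with coefficients in $k$, let $s$ be its Satake parameter, and set $N:=N(s,V_\mu)$. Then
\begin{equation*}
H^i_c(\Sh_{K,\overline\Q},k)_\m=0\quad\text{for }i>d+N,\qquad\qquad H^i(\Sh_{K,\overline\Q},k)_\m=0\quad\text{for }i<d-N.
\end{equation*}
In particular, if $\Sh_K$ is proper, then its cohomology localized at $\m$ lies in degrees $[d-N,d+N]$.
\end{theorem}

\begin{atom}
For generic $s$ we have $N=0$. For the trivial Hecke character we have $N=d$, and the bound is attained. If exactly one root takes the value $p$ on $s$, then $N\le1$, so a proper Shimura variety has at most three nonzero localized cohomology groups, whatever its dimension. For $G=\GL_n$ and $V=\bigwedge^rk^n$, a nilpotent with Jordan blocks of sizes $n_1,n_2,\ldots$ contributes the sum of the $r$ largest among the numbers $n_j-1,n_j-3,\ldots,1-n_j$.

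The theorem has a local source. Let $\check G$ be a split reductive group over a nonarchimedean local field $F$ with residue field $\F_q$ and dual group $G$. In Zhu's category $\Shv(\Isoc_{\check G})$, let $\delta_V$ be the result of applying the Hecke operator for $V$ to the compact induction of the trivial representation of $\check G(O_F)$. We call an object of this category \emph{connective} if its costalks satisfy the bounds of Definition~\ref{def:connective}. For $k=\overline\Q_\ell$, this means connective for Zhu's exotic t-structure. If $k=\overline\F_\ell$ and $G$ has a factor of type $E_7$, resp.\ $E_8$, we also assume that $\ell\ne19$, resp.\ $\ell\neq31$.
\end{atom}

\begin{theorem}
\label{thm:local}
Let $\cF\in\Shv(\Isoc_{\check G})$ be connective, let $V$ be a tilting representation of $G$, and let $\m$ be a maximal ideal of the spherical Hecke algebra with Satake parameter $s$. Then
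\begin{equation*}
\Ext^i(\delta_V,\cF)_\m=0\quad\text{for }i>N(s,V).
\end{equation*}
\end{theorem}

\begin{atom}
The new content of both theorems is Theorem~\ref{thm:spectral}, a statement about coherent sheaves on $\cX$. The only deep input to its proof is the work of Achar--Hardesty recalled in Theorem~\ref{thm:AH}. To pass to the automorphic side, we use the results of the preprints \cite{Zhu,YZ} stated in Theorems~\ref{thm:zhu} and \ref{thm:igusa}. We do not treat non-split primes, deeper level at $p$, or small $\ell$, and so we do not obtain the conjecture of \cite{KS} in every case.
\end{atom}

\subsection{Strategy of the proof}

\begin{atom}
Propp bounds the universal trace functor one nilpotent orbit at a time, using Jacobson--Morozov gradings in the direction of the monodromy operator. We do not invoke his theorem, but we adopt this plan in the Koszul dual direction, that of singular support. The principle that singular support records Arthur's $\SL_2$ is due to Arinkin--Gaitsgory \cite{AG}; for related work on local Arthur parameters, see \cite{BK}.

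The universal trace functor of the derived Satake category yields a functor $\Theta$ from graded equivariant coherent sheaves on $\g^*$ to $\Coh(\cX)$. It sends $V\otimes\cO$ to $V\otimes\cS_G$, and converts the grading into cohomological degree. We study $\RHom(\Theta(-),\cG)$ in three steps.

First, $\Theta$ sends line bundles on the Grothendieck--Springer resolution to traces of explicit objects of the affine Hecke category. Connectivity of $\cG$ therefore gives a bound on each Andersen--Jantzen sheaf. The shifts in these bounds are exactly those which define Achar--Hardesty's co-t-structure on $\cN$, so we obtain a bound on every silting complex. Second, after localizing at $s$, only the silting complexes supported on a closed subset $Z_s\subset\cN$ matter. Third, tensoring with $V$ moves these through at most $N(s,V)$ steps of the co-t-structure. This last fact takes the place of the hard Lefschetz theorem.
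\end{atom}

\subsection{Overview}

Section~\ref{sec:silting} bounds the effect of tensoring with $V$ on silting complexes. Section~\ref{sec:trace} constructs $\Theta$ and establishes its two key properties. Section~\ref{sec:main} proves the spectral estimate, and deduces Theorems~\ref{thm:local} and \ref{thm:shimura}.

\subsection{Assumptions and notation}

\begin{atom}
We keep the assumptions of \S\ref{atm:N}, and fix a square root of $q$ in $k$. Functors and fiber products are derived, and $\Coh$ denotes the bounded derived category of coherent sheaves. We write $\QC^!$ for its ind-completion, and $\Hom$ for $H^0\RHom$.

Fix $T\subset B=TU$ in $G$, with Weyl group $W$. Set $\n:=\operatorname{Lie}U$, $\cB:=G/B$, and $n:=\dim\cB$. The line bundle $\cO(\lambda)$ on $\cB$ is globally generated when $\lambda$ is dominant, so that $\omega_\cB=\cO(-2\rho)$. Let $d_\lambda$ be the number of positive coroots which are not orthogonal to $\lambda$.

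We identify $\g\cong\g^*$ by an invariant form. The group $\wt G:=G\times\bG_m$ acts on $\g^*$, with linear functions in weight $2$. The twist $\langle1\rangle$ lowers weights by $1$. Thus $\{1\}:=\langle-1\rangle[1]$ preserves the \emph{total degree}, that is, the sum of the cohomological degree and the weight. Let $\wt\cN\subset\wt\g$ be the Springer and Grothendieck--Springer resolutions, and let $A_\lambda$ and $\wt A_\lambda$ be the pushforwards of $\cO(\lambda)$ from these spaces to $\cN$ and $\g^*$, respectively.
\end{atom}

\begin{atom}
\label{atm:symmetries}
We use three standard properties of the numbers $N_e(V)$, for $V$ tilting. Since $\tau_e$ is conjugate to its inverse, $N_e(V)=N_e(V^*)$. Applying a Chevalley involution then gives $N(s^{-1},V)=N(s,V)$. Finally, $N_{e'}(V)\le N_e(V)$ if $e'$ lies in the closure of the orbit of $e$. In characteristic $0$, this holds because $N_e(V)+1$ is the order of nilpotency of $e$ on $V$. It follows in good characteristic, since the poset of orbits and their associated cocharacters are the same as in characteristic $0$ \cite{Spa,Pre}.
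\end{atom}

\section{Silting complexes on the nilpotent cone}
\label{sec:silting}

\begin{atom}
In this section, we show that a tilting module acts with bounded amplitude on the silting complexes supported on a closed subset of $\cN$, and that the bound is given by Jacobson--Morozov weights.
\end{atom}

\subsection{Recollections}

\begin{atom}
\label{atm:tilting}
Set $\sD:=\Coh(\cN/\wt G)$. For a closed $G$-stable subset $Z\subset\cN$, let $\sD_Z\subset\sD$ consist of the objects supported set-theoretically on $Z$.

Let $C$ be the orbit of $e$. The stabilizer of $e$ in $\wt G$ is an extension of $H_e\times\bG_m$ by a unipotent group. Here $H_e$ is the reductive part of the centralizer of $e$, and $\bG_m$ is embedded by $z\mapsto(\tau_e(z),z)$. An equivariant vector bundle on $C$ is \emph{tilting} if its fiber at $e$ is inflated from a tilting module of $H_e$. Tilting modules of $H_e$ generate its bounded derived category and are closed under tensor products \cite{AHR}. Tilting modules of $G$ restrict to tilting modules of $H_e$ \cite{AH3}. In characteristic $0$, every finite-dimensional module is tilting.
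\end{atom}

\begin{theorem}[Achar--Hardesty \cite{AH1,AH2}]
\label{thm:AH}
There is a full additive subcategory $\sS\subset\sD$, closed under summands and $\{\pm1\}$ and containing $\cO_\cN$, with the following properties.
\begin{enumerate}
\item $\Hom(S,S'[i])=0$ for $S,S'\in\sS$ and $i>0$.
\item $\sS$ lies in the closure under extensions and summands of the objects $A_\lambda\langle d_\lambda\rangle\{m\}[-j]$, where $\lambda$ is antidominant, $m\in\Z$, and $j\ge0$.
\item Up to $\{m\}$, the indecomposable objects of $\sS$ are complexes $S(C,\cT)$ indexed by an orbit $C$ and an indecomposable tilting bundle $\cT$ on $C$. The complex $S(C,\cT)$ is supported on $\overline C$. Away from $\overline C\setminus C$, it is the pushforward of $\cT$, up to a shift and twist depending only on $C$.
\end{enumerate}
\end{theorem}

\begin{atom}
\label{atm:weights}
Set $\sS_Z:=\sS\cap\sD_Z$. Let $C$ be an orbit which is open in $Z$, and let $Z':=Z\setminus C$. Restriction identifies $\sD/\sD_{Z'}$ with $\Coh((\cN\setminus Z')/\wt G)$, in which the objects supported on $C$ are generated by twists of tilting bundles. By induction, $\sS_Z$ generates $\sD_Z$ as a thick subcategory.

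Let $\sD_Z(\le m)$, resp.\ $\sD_Z(\ge m)$, be the closure under extensions and summands of the $\sS_Z[j]$ with $j\le m$, resp.\ $j\ge m$. There are no nonzero maps from $\sD_{Z_1}(\le m)$ to $\sD_{Z_2}(\ge m+1)$, for any $Z_1,Z_2$. Since $\sS_Z$ is a silting subcategory of $\sD_Z$, each $Y\in\sD_Z$ lies in a triangle
\begin{equation}
\label{eqn:decomp}
Y_{\le m}\to Y\to Y_{>m},\qquad Y_{\le m}\in\sD_Z(\le m),\quad Y_{>m}\in\sD_Z(\ge m+1);
\end{equation}
see \cite[\S2]{AI}. In particular, $Y\in\sD_Z(\le m)$ if and only if $\Hom(Y,\sS_Z[j])=0$ for all $j>m$. Dually, $Y\in\sD_Z(\ge m)$ if and only if $\Hom(\sS_Z[j],Y)=0$ for all $j<m$.
\end{atom}

\subsection{Tensoring with a tilting module}

\begin{lemma}
\label{lem:quotient}
Let $Z'\subset\cN$ be closed and $G$-stable, let $S,S'\in\sS$, and let $i>0$. Then every morphism $S\to S'[i]$ in $\sD/\sD_{Z'}$ vanishes.
\end{lemma}

\begin{proof}
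Such a morphism is represented by a map $a\colon S\to M$ and a triangle $S'[i]\to M\to Y$ with $Y\in\sD_{Z'}$. Decompose $Y$ as in \eqref{eqn:decomp}, with $m=0$. The composition $S\to Y$ lifts to $Y_{\le0}$. The composition $Y_{\le0}\to Y\to S'[i+1]$ vanishes, so $Y_{\le0}\to Y$ lifts to $M$. Hence $a$ is the sum of a map factoring through $Y_{\le0}$ and a map whose composition with $M\to Y$ is zero. The former vanishes in the quotient. The latter factors through $S'[i]$, and so is zero.
\end{proof}

\begin{proposition}
\label{prop:amplitude}
Let $V$ be a tilting module of $G$, let $Z\subset\cN$ be closed and $G$-stable, and suppose that $N_e(V)\le N$ for all $e\in Z$. Then
\begin{equation*}
V\otimes\sS_Z\subset\sD_Z(\le N)\cap\sD_Z(\ge-N).
\end{equation*}
\end{proposition}

\begin{proof}
We induct on the number of orbits in $Z$. The hypothesis also holds for $V^*$. By \S\ref{atm:weights} and adjunction, it therefore suffices to show that every map
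\begin{equation*}
\alpha\colon V\otimes S\to S'[i]
\end{equation*}
vanishes, where $S,S'\in\sS_Z$ are indecomposable and $i>N$. Choose an orbit $C$ which is open in $Z$, and set $Z':=Z\setminus C$.

If $S\in\sS_{Z'}$, then $V\otimes S\in\sD_{Z'}(\le N)$ by induction, so $\alpha=0$. If $S'\in\sS_{Z'}$, then $V^*\otimes S'[i]\in\sD_{Z'}(\ge1)$ by induction, so again $\alpha=0$. The latter case shows that, for any $S\in\sS_Z$,
\begin{equation}
\label{eqn:case2}
\Hom(V\otimes S,\sD_{Z'}(\ge N+1))=0.
\end{equation}

It remains to treat $S=S(C,\cT)\{m\}$. Let $e\in C$, and let $V=\bigoplus_jV_j$ be the decomposition into $\tau_e$-weight spaces. The subspaces $\bigoplus_{j'\ge j}V_{j'}$ are preserved by the stabilizer of $e$, whose unipotent radical acts trivially on the subquotients. So $V\otimes\cT$ is filtered by the bundles $(V_j\otimes\cT)\langle-j\rangle$ with $|j|\le N$, where $V_j\otimes\cT$ is tilting by \S\ref{atm:tilting}. Since $\langle-j\rangle=\{j\}[-j]$, Theorem~\ref{thm:AH}(3) shows that the image of $V\otimes S$ in $\sD/\sD_{Z'}$ is an iterated extension of objects of $\sS[j]$ with $|j|\le N$.

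By Lemma~\ref{lem:quotient}, $\alpha$ vanishes in $\sD/\sD_{Z'}$. Hence it factors through some $Y\in\sD_{Z'}$. By \eqref{eqn:case2}, it then factors through $Y_{\le N}$, which admits no nonzero map to $S'[i]$.
\end{proof}

\section{The spherical trace functor}
\label{sec:trace}

\begin{atom}
In this section, we construct the functor $\Theta$ and evaluate it on the sheaves $\wt A_\lambda$. We then show that, near a Satake parameter $s$, it only detects a closed subset of $\cN$.
\end{atom}

\subsection{Construction}

\begin{atom}
Let $\phi$ be the self-map $u\mapsto u^q$ of the adjoint quotient $G/G$. Its derived fixed points form the stack of tame Langlands parameters
\begin{equation*}
\cX=\{(g,u)\in G\times G:gug^{-1}=u^q\}/G.
\end{equation*}
Let $\cS_G$ be the structure sheaf of the classical closed substack $\{u=1\}\cong G/G$. The ring $\cO(G)^G=\cO(T)^W$ acts on all $\Ext$-groups on $\cX$ through the coordinate $g$, and we write $(-)_s$ for localization at $s\in T$.

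Let $X$ be $U/B$ or $\B G$, mapping to $G/G$ in the evident way. The map $\phi$ lifts to $X$. As in \cite[\S C.3]{Pro}, the \emph{universal trace functor}
\begin{equation*}
[-]\colon\Coh(X\times_{G/G}X)\to\Coh(\cX)
\end{equation*}
is given by pulling back to $(X\times_{G/G}X)\times_{X\times X}X$, where the last factor maps by the graph of $\phi$, and then pushing forward to $\cX$. For $X=U/B$, its source is the affine Hecke category. For $X=\B G$, it is the derived Satake category $\Coh(\Omega)$, where $\Omega:=(1\times_G1)/G$.
\end{atom}

\begin{atom}
\label{atm:log}
We now choose coordinates near $u=1$. Write $\g=\mathfrak z\oplus\g'$ with $\g'=[\g,\g]$, and let $t_1,\ldots,t_c$ be a basis of the characters of $G$. Define an equivariant map $\log\colon G\to\g$ as follows. Its $\mathfrak z$-component has coordinates $t_i(u)-1$. Its $\g'$-component is the orthogonal projection of $\Ad_u-1\in\End(\g')$ to $\operatorname{ad}\g'\cong\g'$; the Killing form is nondegenerate by our assumption on $\ell$.

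Then $\log(1)=0$ and $d\log_1=\mathrm{id}$, and $\log(U)\subset\n$ by equivariance. The zeros of $\log$ in its \'etale locus form a finite invariant set, hence are central. So there is an invariant affine open $G^\circ\ni1$ on which $\log$ is \'etale and vanishes only at $1$.

Write $x:=\log u$, and use subscripts for coordinates in a basis of $\g$. Near the locus $u=1$, the stack $\cX$ is the quotient by $G$ of the spectrum of the Koszul algebra
\begin{equation*}
\mathcal A:=\cO(G\times G^\circ)[\epsilon_j],\qquad d\epsilon_j=(\Ad_gx-\log u^q)_j.
\end{equation*}
Likewise, $\Omega$ is the quotient of the spectrum of the exterior algebra $\Lambda:=k[\epsilon_j]=\bigwedge(\g^*[1])$. In these terms, the trace of an equivariant $\Lambda$-module $L$ is
\begin{equation*}
[L]=\cO(G)\otimes L,
\end{equation*}
viewed as an $\mathcal A$-module by setting $u=1$.
\end{atom}

\begin{atom}
Let $R:=\Sym(\g[-2])$, with generators $\xi_j$ dual to the $\epsilon_j$. Koszul duality sends $L$ to the dg-module
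\begin{equation*}
\kappa(L):=\RHom_\Lambda(k,L)=\Big(R\otimes L,\ d_L+\sum\nolimits_j\xi_j\epsilon_j\Big).
\end{equation*}
It identifies $\Coh(\Omega)$ with the thick subcategory of equivariant $R$-modules generated by the $V\otimes R$. On the other hand, grading by total degree turns any $M\in\Coh(\g^*/\wt G)$ into an object $\tot M$ of this subcategory. We define
\begin{equation*}
\Theta\colon\Coh(\g^*/\wt G)\to\Coh(\cX),\qquad\Theta(M):=[\kappa^{-1}\tot M].
\end{equation*}
This functor is exact and commutes with tensoring by representations of $G$. It satisfies $\Theta(\cO)=\cS_G$ and $\Theta(M\langle1\rangle)=\Theta(M)[1]$. We apply it to objects of $\sD$ by pushing them forward to $\g^*$.
\end{atom}

\subsection{Line bundles on the Grothendieck--Springer resolution}

\begin{atom}
Let $\cI_\lambda$ be the object of the affine Hecke category obtained by pushing forward $\cO(\lambda)\boxtimes\cO(-2\rho)$ along
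\begin{equation*}
(\cB\times\cB)/G=\B B\times_{\B G}\B B\to U/B\times_{G/G}U/B.
\end{equation*}
\end{atom}

\begin{proposition}
\label{prop:line-bundles}
For every weight $\lambda$, we have $[\cI_\lambda]\simeq\Theta(\wt A_\lambda)[n]$.
\end{proposition}

\begin{proof}
Let $\cI'_\lambda\in\Coh(\Omega)$ be the pushforward of $\cO(\lambda)\boxtimes\cO(-2\rho)$ along $\B B\times_{U/B}\B B\to\Omega$. We first show that $[\cI_\lambda]\simeq[\cI'_\lambda]$, which is an instance of the cyclicity of traces.

The map $\phi$ is the identity on $\B B$ and $\B G$. By base change, both traces are therefore pushforwards of this line bundle from the same stack. It classifies pairs $b_1,b_2\in\B B$, together with an isomorphism $\alpha\colon b_2\to b_1$ of their images in $U/B$ and an isomorphism $\beta\colon b_1\to b_2$ of their images in $\B G$. The two maps to $\cX$ send such data to the images of $b_2$ and $b_1$ in $G/G$, equipped with $\beta\alpha$ and $\alpha\beta$, respectively. Since $\phi$ fixes $\beta$, the latter gives an isomorphism between these two maps.

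Next, $\log$ identifies $\B B\times_{U/B}\B B$ with $(0\times_\n0)/B$. Hence
\begin{equation*}
\cI'_\lambda\simeq\RG\Big(\cB,\bigwedge(\n^*[1])\otimes\cO(\lambda-2\rho)\Big),
\end{equation*}
where $\Lambda$ acts through $\g^*\to\n^*$. Now $\kappa(\bigwedge(\n^*[1]))$ is the Koszul cochain complex of the regular sequence $\n\subset R$. It is quasi-isomorphic to $R/(\n)\otimes\bigwedge^n\n^*[n]$. As $\wt\g=G\times^B\n^\perp$ and $\bigwedge^n\n^*=\cO(2\rho)$, we obtain $\kappa(\cI'_\lambda)\simeq\tot\wt A_\lambda[n]$.
\end{proof}

\subsection{Localizing at a Satake parameter}

\begin{atom}
In positive characteristic, the equations of $\cX$ need not be linearizable in $x$. The following lemma shows that only their linear terms will matter.
\end{atom}

\begin{lemma}
\label{lem:division}
There is an equivariant map $P\colon G\times G^\circ\to\End(\g)$ such that $\Ad_gx-\log u^q=P(g,u)x$. It satisfies $P(g,1)=\Ad_g-q$.
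\end{lemma}

\begin{proof}
The second assertion follows from the first by differentiating at $u=1$. For the first, it suffices to write $\log u^q$ as an equivariant matrix applied to $x$. On $\mathfrak z$, use the factorization $t^q-1=(1+t+\cdots+t^{q-1})(t-1)$.

Let $x'$ and $y'$ be the $\g'$-components of $x$ and $\log u^q$. They commute for $u\in T$, hence for all $u$. Let $p_i$ be homogeneous generators of $\cO(\g')^G$, of degrees $m_i$. By Kostant's criterion, which holds under our assumption on $\ell$ \cite[\S7]{Jan}, the gradients $\nabla p_i(x')$ form a basis of the centralizer of $x'$ whenever $x'$ is regular. On this locus, $y'=\sum_ia_i\nabla p_i(x')$ for unique invariant functions $a_i$. Its complement in $G^\circ$ has codimension at least $2$, so the $a_i$ extend to $G^\circ$. Finally, Euler's identity gives
\begin{equation*}
(m_i-1)\nabla p_i(x')=\operatorname{Hess}(p_i)(x')\,x',
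\end{equation*}
and $m_i-1$ is positive and less than the Coxeter number, hence invertible in $k$.
\end{proof}

\begin{atom}
Let $\Kos$ be the Koszul complex on $G\times\g^*$ of the section $(g,\xi)\mapsto\xi\circ(\Ad_g-q)$. It is $\wt G$-equivariant, lies in cohomological degrees $[-\dim\g,0]$, and has a unit map $\eta\colon\cO\to\Kos$. We also regard it as a complex of quasi-coherent sheaves on $\g^*/\wt G$.
\end{atom}

\begin{lemma}
\label{lem:adjoint}
For $M,M'\in\Coh(\g^*/\wt G)$, there is an $\cO(G)^G$-linear map
\begin{equation*}
\Hom(M',\Kos\otimes M)\to\Hom_\cX(\Theta(M'),\Theta(M))
\end{equation*}
which sends $\eta\circ\iota$ to $\Theta(\iota)$, for every $\iota\colon M'\to M$.
\end{lemma}

\begin{proof}
We compute the right adjoint of the trace functor on $\Coh(\Omega)$. Set $\mathcal A':=\mathcal A[\theta_i]$, with $d\theta_i=x_i$. The $x_i$ form a regular sequence cutting out $u=1$, so the map $\mathcal A'\to\cO(G)\otimes\Lambda$ killing the $x_i$ and $\theta_i$ is a quasi-isomorphism. By Lemma~\ref{lem:division}, it has the equivariant $\cO(G)$-linear section
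\begin{equation*}
\epsilon_j\mapsto\epsilon_j-\sum\nolimits_iP_{ji}\theta_i.
\end{equation*}
The right adjoint is therefore $\Hom_{\mathcal A}(\mathcal A',-)$, followed by restriction to $\Lambda$ along this section. It need not be derived, as $\mathcal A'$ is a finite semi-free $\mathcal A$-module.

Apply this to $[L]=\cO(G)\otimes L$, on which the $x_i$ act by zero. The result is
\begin{equation*}
L^+:=k[\theta_i]^*\otimes\cO(G)\otimes L,
\end{equation*}
with differential $d_L$. The generator $\epsilon_j$ acts on it by $\epsilon_j-\sum_iP_{ji}(g,1)\theta_i$, where $\epsilon_j$ acts on $L$ and $\theta_i$ acts by contraction. The unit of the adjunction is the evident inclusion $L\to L^+$. Since $P(g,1)=\Ad_g-q$, the formula for $\kappa$ gives
\begin{equation*}
\kappa(L^+)\simeq\tot(\Kos)\otimes_R\kappa(L),
\end{equation*}
and the unit corresponds to $\eta$. Taking $\kappa(L)\simeq\tot M$, we obtain
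\begin{equation*}
\Hom_\cX(\Theta(M'),\Theta(M))\cong\Hom(\tot M',\tot(\Kos\otimes M)),
\end{equation*}
where the right-hand side is computed in equivariant $R$-modules. The desired map is induced by $\tot$.
\end{proof}

\begin{atom}
For $t\in T$, set $\g_t:=\{\xi\in\g:\Ad_t^{-1}\xi=q\xi\}$. Let $Z_s$ be the closure of $G\cdot(\g_s\cap\cN)$. By \S\ref{atm:symmetries},
\begin{equation}
\label{eqn:N-on-Z}
N_e(V)\le N(s,V)\quad\text{for all }e\in Z_s.
\end{equation}
\end{atom}

\begin{proposition}
\label{prop:localization}
Let $s\in T$. There are a triangle $J\xrightarrow{\iota}\cO_\cN\to Y$ in $\sD$ with $Y\in\sD_{Z_s}$, and a function $f\in\cO(G)^G$ with $f(s)\ne0$, such that $f\cdot\Theta(\iota)=0$.
\end{proposition}

\begin{proof}
The space $\g_t$ is the sum of the $T$-weight spaces of $\g$ whose weight takes the value $q^{-1}$ on $t$. So the set of $t\in T$ with $\g_t\subset\g_s$ is open. Choose $f_0\in\cO(T)^W$ with $f_0(s)\ne0$ which vanishes outside the union of the $W$-translates of this set. Suppose that $f_0(g)\ne0$, and that $\xi\in\cN$ satisfies $\Ad_g^{-1}\xi=q\xi$. The same equation holds for the semisimple part of $g$, and hence $\xi\in Z_s$.

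Let $I\subset\cO_{\g^*}$ be the ideal of $Z_s$, and set $M:=(\Kos\otimes\cO_\cN)[f_0^{-1}]$. By the above, $M$ has finitely many nonzero cohomology sheaves, each killed by a power of $I$. Thus $M$ is an iterated extension of finitely many, say $a$, shifted equivariant sheaves killed by $I$.

For a sheaf $M_0$ killed by $I$, the map $I\otimes M_0\to M_0$ vanishes in the equivariant derived category, as it factors through the underived tensor product. Next, suppose that $M_1\to M_2\to M_3$ is a triangle, and that the maps $I^{\otimes a_i}\otimes M_i\to M_i$ vanish for $i=1,3$. Then $I^{\otimes a_3}\otimes M_2\to M_2$ factors through $M_1$, and so $I^{\otimes(a_1+a_3)}\otimes M_2\to M_2$ vanishes. We conclude that $I^{\otimes a}\otimes M\to M$ is zero.

Let $\iota\colon J\to\cO_\cN$ be the pullback to $\cN$ of the map of perfect complexes $I^{\otimes a}\to\cO_{\g^*}$. Its cone $Y$ is supported on $Z_s$. The composition $J\to\cO_\cN\to M$ factors through $I^{\otimes a}\otimes M\to M$, so it vanishes. As $J$ is coherent, $\eta\circ\iota\in\Hom(J,\Kos\otimes\cO_\cN)$ is then killed by a power $f$ of $f_0$. Now apply Lemma~\ref{lem:adjoint}.
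\end{proof}

\section{Bounding Hecke operators}
\label{sec:main}

\begin{atom}
In this section, we combine the preceding results into an estimate on $\cX$. We then verify its hypotheses, first for connective sheaves on the stack of isocrystals and then for the sheaf attached to a Shimura variety.
\end{atom}

\subsection{The main result}

\begin{theorem}
\label{thm:spectral}
Let $\cG\in\QC^!(\cX)$. Suppose that $\RHom([\cI_\lambda],\cG)$ is bounded above for every weight $\lambda$, and lies in degrees $\le n-d_\lambda$ when $\lambda$ is antidominant. Then for every tilting module $V$ and every $s\in T$,
\begin{equation*}
\Ext^i(V\otimes\cS_G,\cG)_s=0\quad\text{for }i>N(s,V).
\end{equation*}
\end{theorem}

\begin{proof}
Set $N:=N(s,V)$ and $\omega(M):=\RHom(\Theta(M),\cG)$. Thus $\omega$ is contravariant, and $\omega(M\langle1\rangle)=\omega(M[1])=\omega(M)[-1]$. We proceed in three steps.

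\emph{Step 1: the complex $\omega(S)$ lies in degrees $\le0$ for each $S\in\sS$.} Let $\lambda$ be antidominant. By Proposition~\ref{prop:line-bundles}, $\omega(\wt A_\lambda)$ lies in degrees $\le-d_\lambda$. The subscheme $\wt\cN\subset\wt\g$ is cut out by a regular sequence of invariant functions of weight $2$. So $A_\lambda$ is an iterated extension of objects $\wt A_\lambda\langle-2j\rangle[j]$ with $j\ge0$, on which $\omega$ takes the value $\omega(\wt A_\lambda)[j]$. Hence $\omega(A_\lambda\langle d_\lambda\rangle)$ lies in degrees $\le0$, and the claim follows from Theorem~\ref{thm:AH}(2).

\emph{Step 2: the complex $\omega(V\otimes\cO_\cN)_s$ lies in degrees $\le N$.} Let $\iota$, $Y$, and $f$ be as in Proposition~\ref{prop:localization}, and let $c\in H^i\omega(V\otimes\cO_\cN)$ with $i>N$. The class $fc$ restricts to zero on $V\otimes J$, so it is pulled back from $V\otimes Y$.

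Decompose $Y$ in $\sD_{Z_s}$ as in \eqref{eqn:decomp}, with $m=0$. Since $\cO_\cN\in\sS$, the map $\cO_\cN\to Y$ lifts to $Y_{\le0}$. So $fc$ is pulled back from $V\otimes Y_{\le0}$. By \eqref{eqn:N-on-Z} and Proposition~\ref{prop:amplitude}, this object lies in $\sD_{Z_s}(\le N)$. By Step 1, $\omega(V\otimes Y_{\le0})$ lies in degrees $\le N$. Hence $fc=0$.

\emph{Step 3: we pass from $\cN$ to $\g^*$.} Let $p_1,\ldots,p_r$ be homogeneous generators of $\cO(\g^*)^G$, of degrees $m_j\geq1$. They form a regular sequence cutting out $\cN$. Set
\begin{equation*}
\omega_j:=\omega\big(V\otimes\cO_{\g^*}/(p_1,\ldots,p_j)\big)_s,
\end{equation*}
so that $\omega_0=\RHom(V\otimes\cS_G,\cG)_s$, and $\omega_r$ is the complex of Step 2.

The complex $\omega_0$ is bounded above. Indeed, $V\otimes\cO_{\g^*}$ is a summand of $V\otimes\wt A_0$, which is an iterated extension of the $\wt A_\lambda$ for the weights $\lambda$ of $V$. Now consider the triangles
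\begin{equation*}
\omega_j\to\omega_{j-1}\xrightarrow{p_j}\omega_{j-1}[2m_j].
\end{equation*}
If the top nonzero cohomology of $\omega_{j-1}$ is in degree $i$, then $H^i\omega_j$ surjects onto $H^i\omega_{j-1}$, and $\omega_j$ has no cohomology in higher degrees. So if $\omega_0$ is nonzero, its top degree equals that of $\omega_r$, which is at most $N$.
\end{proof}

\subsection{Sheaves on the stack of isocrystals}

\begin{atom}
We now recall what we need from \cite{Zhu}. The stack $\Isoc_{\check G}$ has strata $i_b$ indexed by the Kottwitz set, and sheaves on the stratum of $b$ are complexes of smooth representations of $\check G_b(F)$. Let $d_b$ be the pairing of the Newton point of $b$ with the sum of the positive roots of $\check G$. The object $\delta_V$ is the pushforward of the Satake sheaf of $V$ from the stack of local shtukas at hyperspecial level. The spherical Hecke algebra acts on it.

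Let $\mathcal H$ be the monoidal category of Iwahori-equivariant constructible complexes on the affine flag variety of $\check G$. For $w$ in the extended affine Weyl group, let $\Delta_w\in\mathcal H$ be the standard perverse sheaf. Let $\IC$ be the constant perverse sheaf on the finite flag variety. Let $J_\lambda$ be the Wakimoto sheaves, so that $J_\lambda=\Delta_{t_\lambda}$ for $\lambda$ antidominant.
\end{atom}

\begin{theorem}[Zhu \cite{Zhu}]
\label{thm:zhu}
Under the assumptions of Theorem~\ref{thm:local}, there is an exact functor $\Ch\colon\mathcal H\to\Shv(\Isoc_{\check G})$ with the following properties.
\begin{enumerate}
\item $\Ch(\Delta_w\star\cK)\simeq\Ch(\cK\star\Delta_w)$ for all $w$ and all $\cK\in\mathcal H$.
\item If $w$ has minimal length in its conjugacy class, then for some $b$,
\begin{equation*}
\Ch(\Delta_w)\simeq i_{b,!}\,\text{\rm c-ind}_{K_w}^{\check G_b(F)}\big(\RG_c(X_w,k)[\dim X_w]\big)[-d_b].
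\end{equation*}
Here $K_w\subset\check G_b(F)$ is a parahoric subgroup, and $X_w$ is an affine variety, namely a Deligne--Lusztig variety of the reductive quotient of $K_w$.
\item The thick subcategory generated by the image of $\Ch$ contains the $\delta_V$, and admits a fully faithful exact functor $\bL$ to $\Coh(\cX)$ with
\begin{equation*}
\bL(\Ch(J_\lambda\star\IC))\simeq[\cI_\lambda],\qquad\qquad\bL(\delta_V)\simeq V\otimes\cS_G.
\end{equation*}
The latter isomorphism matches the actions of the spherical Hecke algebra and of $\cO(G)^G$, via the Satake isomorphism.
\end{enumerate}
\end{theorem}

\begin{atom}
In (3), the functor $\bL\circ\Ch$ is the universal trace functor composed with the equivalence of Bezrukavnikov \cite{Bez} and Bezrukavnikov--Riche \cite{BR}. This equivalence sends $J_\lambda$ to $\cO(\lambda)$ on the diagonal, and $\IC$ to $\cI_0$.\footnote{We have translated to the $*$-convolution and the usual dual group. In Bezrukavnikov's normalization, $\IC$ corresponds to $\cO(-\rho)\boxtimes\cO(-\rho)$. Conjugating by $\cO(\rho)$ gives our normalization, and changes $\bL$ by a line bundle. The argument is unaffected by composing $\bL$ with a shift or a line bundle.} In (2), the variety $X_w$ is affine because it is attached to an element of minimal length in a twisted conjugacy class \cite{BoR}.
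\end{atom}

\begin{definition}
\label{def:connective}
An object $\cF\in\Shv(\Isoc_{\check G})$ is \emph{connective} if $\RHom_{K'}(\tau,i_b^!\cF)$ lies in degrees $\le d_b$ for every $b$, every compact open subgroup $K'\subset\check G_b(F)$, and every finite-dimensional smooth representation $\tau$ of $K'$.
\end{definition}

\begin{lemma}
\label{lem:standard}
If $\cF$ is connective, then $\RHom(\Ch(\Delta_w),\cF)$ lies in degrees $\le0$ for every $w$.
\end{lemma}

\begin{proof}
Suppose first that $w$ has minimal length in its conjugacy class. By Theorem~\ref{thm:zhu}(2), the complex in question is
\begin{equation*}
\RHom_{K_w}\big(\RG_c(X_w,k)[\dim X_w],i_b^!\cF\big)[d_b].
\end{equation*}
The first argument lies in degrees $\ge0$, since $X_w$ is smooth and affine. The claim follows from the definition.

In general, we use Deligne--Lusztig reduction and induct on the length of $w$. By He--Nie \cite{HN}, we may pass from $w$ to an element of minimal length by conjugating by simple reflections $\sigma$, without ever increasing the length. If $\sigma w\sigma$ has the same length as $w$, then $\Ch(\Delta_w)\simeq\Ch(\Delta_{\sigma w\sigma})$ by Theorem~\ref{thm:zhu}(1). If $w=\sigma v\sigma$ with $v$ shorter, then $\Ch(\Delta_w)\simeq\Ch(\Delta_v\star\Delta_\sigma\star\Delta_\sigma)$. The object $\Delta_\sigma\star\Delta_\sigma$ is an iterated extension of $\Delta_\sigma$, $\Delta_\sigma[-1]$, and the unit. So $\Ch(\Delta_w)$ is an iterated extension of $\Ch(\Delta_{v\sigma})$, $\Ch(\Delta_{v\sigma})[-1]$, and $\Ch(\Delta_v)$, to which the inductive hypothesis applies.
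\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The functor $\RHom(-,\cF)$ defines an ind-object of the source of $\bL$. Let $\cG\in\QC^!(\cX)$ be its image, so that $\RHom(\bL(-),\cG)\simeq\RHom(-,\cF)$. By Theorem~\ref{thm:zhu}(3), it suffices to verify the hypotheses of Theorem~\ref{thm:spectral} for
\begin{equation*}
\RHom([\cI_\lambda],\cG)\simeq\RHom(\Ch(J_\lambda\star\IC),\cF).
\end{equation*}
Each object of $\mathcal H$ is a finite iterated extension of shifts of standard sheaves. So these complexes are bounded above, by Lemma~\ref{lem:standard}.

Now let $\lambda$ be antidominant, and let $y$ be the shortest element of $Wt_\lambda W$. Then $t_\lambda$ equals $yv$ or $vy$, where $v\in W$ has length $d_\lambda$ and the lengths add. By Theorem~\ref{thm:zhu}(1), we may convolve with $\IC$ on either side, so we may assume that $t_\lambda=yv$. Since $\Delta_v\star\IC\simeq\IC[-d_\lambda]$, we have
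\begin{equation*}
J_\lambda\star\IC\simeq\Delta_y\star\IC[-d_\lambda].
\end{equation*}
The Bruhat stratification exhibits $\IC$ as an iterated extension of the $\Delta_z[n-l(z)]$ for $z\in W$, where $l$ denotes the length. Moreover, $\Delta_y\star\Delta_z\simeq\Delta_{yz}$. So $J_\lambda\star\IC$ is an iterated extension of the $\Delta_{yz}[n-l(z)-d_\lambda]$. By Lemma~\ref{lem:standard}, our complex lies in degrees $\le n-d_\lambda$.
\end{proof}

\subsection{Shimura varieties}
\label{sec:shimura}

\begin{atom}
Finally, we return to the setting of Theorem~\ref{thm:shimura}, with $\check G=\mathbf G_{\Q_p}$. Factors of type $E_7$ and $E_8$ do not occur in Hodge type. We use the following form of local-global compatibility. It rests on the Igusa stack of \cite{DHKZ} and on Artin vanishing for partially compactified Igusa varieties, an idea introduced in \cite{CS2}.
\end{atom}

\begin{theorem}[Zhu \cite{Zhu}, Yang--Zhu \cite{YZ}]
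\label{thm:igusa}
There is an object $\mathfrak I\in\Shv(\Isoc_{\check G})$ with the following properties.\footnote{Depending on sign conventions, $V_\mu$ should be replaced by its dual in (1). This is harmless by \S\ref{atm:symmetries}.}
\begin{enumerate}
\item There is an isomorphism $\RG_c(\Sh_{K,\overline\Q},k)[d]\simeq\RHom(\delta_{V_\mu},\mathfrak I)$, compatible with the spherical Hecke algebra at $p$.
\item For each $b$, the costalk $i_b^!\mathfrak I$ is either zero or $\RG(\Ig^{b,*},j_!k)$, where $j\colon\Ig^b\hookrightarrow\Ig^{b,*}$ is the partial minimal compactification of the perfect Igusa variety of level $K^p$. The scheme $\Ig^{b,*}$ is affine of dimension $d_b$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:shimura}]
We first show that $\mathfrak I$ is connective. Let $b$, $K'$, and $\tau$ be as in Definition~\ref{def:connective}, with $i_b^!\mathfrak I\ne0$. Since $K^p$ is neat, $K'$ acts freely on $\Ig^b$. So the dual of $\tau$ defines a local system $\mathcal L$ on $\Ig^b/K'$, and
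\begin{equation*}
\RHom_{K'}(\tau,i_b^!\mathfrak I)\simeq\RG(\Ig^{b,*}/K',j_!\mathcal L).
\end{equation*}
The quotient $\Ig^{b,*}/K'$ is the perfection of an affine variety of dimension $d_b$. By Artin vanishing, this complex lies in degrees $\le d_b$.

The representation $V_\mu$ is minuscule, hence tilting. Theorems~\ref{thm:local} and \ref{thm:igusa}(1) now give $H^i_c(\Sh_{K,\overline\Q},k)_\m=0$ for $i>d+N$.

By Poincar\'e duality, $H^i(\Sh_{K,\overline\Q},k)_\m$ is dual to $H_c^{2d-i}(\Sh_{K,\overline\Q},k)_{\m^\vee}$, where $\m^\vee$ has Satake parameter $s^{-1}$. Since $N(s^{-1},V_\mu)=N$, this group vanishes for $i<d-N$.
\end{proof}

\begin{thebibliography}{DHKZ}

\bibitem[AG]{AG} D.~Arinkin and D.~Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. \textbf{21} (2015).

\bibitem[AH1]{AH1} P.~Achar and W.~Hardesty, \emph{Co-t-structures on derived categories of coherent sheaves and the cohomology of tilting modules}, Represent. Theory \textbf{28} (2024).

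\bibitem[AH2]{AH2} P.~Achar and W.~Hardesty, \emph{Silting complexes of coherent sheaves and the Humphreys conjecture}, Duke Math. J. \textbf{173} (2024).

\bibitem[AH3]{AH3} P.~Achar and W.~Hardesty, \emph{Nilpotent centralizers and good filtrations}, Transform. Groups (2022).

\bibitem[AHR]{AHR} P.~Achar, W.~Hardesty, and S.~Riche, \emph{Representation theory of disconnected reductive groups}, Doc. Math. \textbf{25} (2020).

\bibitem[AI]{AI} T.~Aihara and O.~Iyama, \emph{Silting mutation in triangulated categories}, J. Lond. Math. Soc. \textbf{85} (2012).

\bibitem[Art]{Art} J.~Arthur, \emph{Unipotent automorphic representations: conjectures}, Ast\'erisque \textbf{171--172} (1989).

\bibitem[BCHN]{BCHN} D.~Ben-Zvi, H.~Chen, D.~Helm, and D.~Nadler, \emph{Coherent Springer theory and the categorical Deligne--Langlands correspondence}, Invent. Math. \textbf{235} (2024).

\bibitem[Bez]{Bez} R.~Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES \textbf{123} (2016).

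\bibitem[BK]{BK} A.~Bertoloni Meli and T.~Koshikawa, \emph{Cuspidal sheaves on the stack of L-parameters}, arXiv:2611.00220.

\bibitem[BoR]{BoR} C.~Bonnaf\'e and R.~Rouquier, \emph{Affineness of Deligne--Lusztig varieties for minimal length elements}, J. Algebra \textbf{320} (2008).

\bibitem[Boy]{Boy} P.~Boyer, \emph{Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de Kottwitz--Harris--Taylor}, J. Inst. Math. Jussieu \textbf{18} (2019).

\bibitem[BR]{BR} R.~Bezrukavnikov and S.~Riche, \emph{On two modular geometric realizations of an affine Hecke algebra}, preprint (2024).

\bibitem[CS1]{CS1} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem[CS2]{CS2} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. \textbf{199} (2024).

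\bibitem[CT]{CT} A.~Caraiani and M.~Tamiozzo, \emph{On the \'etale cohomology of Hilbert modular varieties with torsion coefficients}, Compos. Math. \textbf{159} (2023).

\bibitem[DHKZ]{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim, and M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, preprint (2024).

\bibitem[HL]{HL} L.~Hamann and S.~Y.~Lee, \emph{Torsion vanishing for some Shimura varieties}, preprint (2023).

\bibitem[HN]{HN} X.~He and S.~Nie, \emph{Minimal length elements of extended affine Weyl groups}, Compos. Math. \textbf{150} (2014).

\bibitem[Jan]{Jan} J.~C.~Jantzen, \emph{Nilpotent orbits in representation theory}, in Lie Theory, Progr. Math. \textbf{228}, Birkh\"auser, 2004.

\bibitem[Kos]{Kos} T.~Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, preprint (2021).

\bibitem[KS]{KS} T.~Koshikawa and S.~W.~Shin, \emph{The non-generic part of the cohomology of Shimura varieties}, preprint.

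\bibitem[Pre]{Pre} A.~Premet, \emph{Nilpotent orbits in good characteristic and the Kempf--Rousseau theory}, J. Algebra \textbf{260} (2003).

\bibitem[Pro]{Pro} O.~Y.~Propp, \emph{Cohomological boundedness of twisted coherent Springer sheaves}, arXiv:2602.17927.

\bibitem[Spa]{Spa} N.~Spaltenstein, \emph{Classes unipotentes et sous-groupes de Borel}, Lecture Notes in Math. \textbf{946}, Springer, 1982.

\bibitem[YZ]{YZ} X.~Yang and X.~Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, preprint (2025).

\bibitem[Zhu]{Zhu} X.~Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.

\end{thebibliography}

\end{document}
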